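\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{enumitem}

\newcommand{\sr}{\hat r}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\FF}{\mathbb F}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{claim}[equation]{Claim}
\newtheorem{ques}[equation]{Question}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{The size-Ramsey number of powers of paths and grids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Clemens, Jenssen, Kohayakawa, Morrison, Mota, Reding and Roberts proved that the $k$th power of the $n$-vertex path has size-Ramsey number $O(n)$, with a constant that is doubly exponential in $k$. We show that the correct order is $2^{\Theta(k)}n$, for any fixed number of colours. More generally, the size-Ramsey number of an $n$-vertex graph of treewidth $w$ and maximum degree $\Delta$ is at most $2^{O(w)}\Delta^{O(1)}n$. We also prove the bound $n^{1+o(1)}$ for $n$-vertex grids of any fixed dimension, for their powers, and for planar graphs of bounded degree. For the square grid the best previous bound was $O(n^{5/4})$.
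\end{abstract}

\maketitle

\section{Introduction}

Write $G\to(F)_q$ if, however the edges of $G$ are coloured with $q$ colours, some colour class contains a copy of $F$. The \emph{Ramsey number} $r_q(F)$ is the least number of vertices of such a graph $G$. The \emph{size-Ramsey number} $\sr_q(F)$, introduced by Erd\H os, Faudree, Rousseau and Schelp~\cite{EFRS}, is the least number of edges. Beck~\cite{Beck} showed that the $n$-vertex path $P_n$ has linear size-Ramsey number, and Friedman and Pippenger~\cite{FP} did the same for trees of bounded degree. Bounded degree alone does not force linearity~\cite{RS}, and the best general upper bound for maximum degree $\Delta$ is $n^{2-2/\Delta+O(\Delta^{-2})}$, due to Campos, Dahia, Marciano and Mota~\cite{CDMM}.

The \emph{$k$th power} $F^k$ of $F$ is obtained by joining all pairs of vertices at distance at most $k$. Clemens, Jenssen, Kohayakawa, Morrison, Mota, Reding and Roberts~\cite{CJ} proved that $\sr_2(P_n^k)=O(n)$ for fixed $k$. Their theorem has been extended to more colours~\cite{HJ}, to graphs of bounded degree and bounded treewidth~\cite{KLWY,BK}, to hypergraphs~\cite{LPY} and to induced copies~\cite{HS}. They also asked for the value of $\limsup_n\sr_2(P_n^k)/n$. Their host graph contains cliques of order $r_2(K_t)$ with $t=(64k)^{2k}$, so their bound on this quantity is doubly exponential in $k$. As far as we know, none of the later proofs gives a singly exponential bound. Our first result determines the quantity up to the constant in the exponent.

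\begin{thm}\label{thm:paths}
For every $q\ge2$ there are $c,C>0$ such that, for all $n>k\ge2$,
\[
2^{ck}n\le\sr_q(P_n^k)\le2^{Ck}n.
\]
\end{thm}

The upper bound is a special case of the following statement.

\begin{thm}\label{thm:tw}
For every $q\ge2$ there is $C=O(9^q)$ such that, for all $w,\Delta\ge1$, every $n$-vertex graph $F$ of treewidth at most $w$ and maximum degree at most $\Delta$ satisfies
\[
\sr_q(F)\le2^{Cw}\Delta^{20q}\,n.
\]
\end{thm}

Theorem~\ref{thm:tw} is a sparse counterpart of the recent bound $r_q(F)\le2^{O_q(\Delta)}n$ of Dragani\'c and Sudakov~\cite{DS}, whose host is a complete graph.

Much less is known when the treewidth is unbounded. Let $G_n^d$ be the $d$-dimensional grid of side $n$, so that $G_n^1=P_n$. The last question in~\cite{CJ} is whether $\sr_2(G_n^d)=O(n^d)$. For $d=2$, the bound $n^{3+o(1)}$ of Clemens, Miralaei, Reding, Schacht and Taraz~\cite{CM} was improved to $O(n^{5/2})$ by Conlon, Nenadov and Truji\'c~\cite{CNT}. For $n$-vertex graphs of maximum degree $\Delta$ in a proper minor-closed class, Dragani\'c, Kaufmann, Munh\'a Correia, Petrova and Steiner~\cite{DK} obtained $n^{3/2-1/(2\Delta)+o(1)}$. We find the correct exponent in all these problems.

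A class $\cC$ of graphs has \emph{asymptotic dimension less than $s$} if for every $\ell$ there is $L$ with the following property: each $F\in\cC$ has a vertex partition $U_1,\dots,U_s$ such that every component of every $F^\ell[U_c]$ has diameter at most $L$ in $F$.

\begin{thm}\label{thm:dim}
Let $\cC$ be a class of graphs of bounded maximum degree and finite asymptotic dimension, and let $q\ge2$ and $\eps>0$. Then $\sr_q(F)=O(n^{1+\eps})$ for all $n$-vertex graphs $F\in\cC$.
\end{thm}

The $d$-dimensional grids have asymptotic dimension less than $2^d$: cut into cubes of side $\ell$ and colour the cubes by the parities of their coordinates. Taking $k$th powers does not increase the dimension. Finally, Bonamy, Bousquet, Esperet, Groenland, Liu, Pirot and Scott~\cite{BB} proved that every proper minor-closed class has asymptotic dimension at most $2$. This gives the next corollary.

\begin{cor}\label{cor}
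For fixed $q$, $d$ and $k$ we have $\sr_q\big((G_n^d)^k\big)=n^{d+o(1)}$. If $F$ is an $n$-vertex graph of bounded degree from a fixed proper minor-closed class, then $\sr_q(F)\le n^{1+o(1)}$.
\end{cor}

We do not know whether the $o(1)$ can be removed, so the question from~\cite{CJ} is answered only at the level of the exponent.

Throughout, $[m]=\{1,\dots,m\}$. A \emph{$c$-clique} is a set all of whose pairs have colour $c$, and \emph{$c$-neighbours} are defined likewise. Section~\ref{sec:outline} describes the two host graphs. Theorems~\ref{thm:paths} and~\ref{thm:tw} are proved in Section~\ref{sec:tw}, and Theorem~\ref{thm:dim} in Section~\ref{sec:dim}. Section~\ref{sec:open} lists what remains open.

\section{Outline of the proofs}\label{sec:outline}

As in~\cite{CJ}, the host for Theorem~\ref{thm:tw} is a blow-up of a power of an expander. Here the power is $2q$, whatever $F$ is, and we never look for a very large monochromatic clique. Instead we consider \emph{cores}, which are sets containing many monochromatic cliques of order $O(w)$. We try to prove by induction on $j$ that every large subset of a typical ball of radius $j$ contains cores in $j+1$ colours. This must fail for some $j\le q$. At the first failure we find a colour that is dense in many subsets of balls, and that also has cores in all large subsets of the balls of the previous radius. The first property lets us move along the expander. The second lets us embed a bounded piece of $F$ at each stop.

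The host for Theorem~\ref{thm:dim} is different. Tile the square grid by $r\times r$ squares, and take the $r$ diagonal translates of this tiling. Each edge is cut by only one of the tilings. So if every tile is given a value in $\FF_p$, we obtain a map from the grid to $\FF_p^r$ that changes at most one coordinate along each edge. For suitable values the map is injective even when $p^r$ is linear in the number of vertices. A colouring might distinguish the coordinate directions, so we allow many more than $r$ directions, in general position. Ramsey's theorem then selects directions that behave alike, and any $r$ of them still span the space. The values of the tiles are found by dependent random choice.

The second proof uses three classical results, all of which can be found in~\cite{GRS}.

\begin{thm}\label{thm:classical}
Fix a number $q$ of colours.
\begin{enumerate}[label=\rm(\roman*)]
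\item {\rm(van der Waerden)} For every $s$ there is $W$ such that every colouring of $[W]$ has a monochromatic arithmetic progression with $s+1$ terms.
\item {\rm(Ramsey)} For all $W$ and $m'$ there is $m$ such that, for every colouring of the subsets of $[m]$ of size at most $W$, there is an $m'$-set inside which the colour depends only on the size.
\item {\rm(Product Ramsey theorem)} For all $k_1,\dots,k_m$ and $T$ there is $M$ such that, for every colouring of $\prod_j\binom{[M]}{k_j}$, there are $T$-sets $A_j\subseteq[M]$ with $\prod_j\binom{A_j}{k_j}$ monochromatic.
\end{enumerate}
\end{thm}

\section{Proof of Theorems~\ref{thm:paths} and~\ref{thm:tw}}\label{sec:tw}

Put $b=2(w+1)$ and $m=b^2\Delta$. We first cut $F$ into small pieces, by the method used for protrusion decompositions in~\cite{BF}.

\begin{lem}\label{lem:regions}
Let $F$ be connected, with treewidth at most $w$ and maximum degree at most $\Delta$. Then $V(F)$ has a partition into non-empty \emph{regions}, which form the nodes of a rooted tree, such that every edge lies in a region or joins a region to one of its children. Moreover, for every region $R$,
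\begin{enumerate}[label=\rm(\roman*)]
\item $|R|\le m$, and $R$ has at most $m\Delta$ children;
\item $F[R]$ has a tree-decomposition with bags of size at most $b$ such that, for each child $R'$, the set $A(R')=N(R')\cap R$ lies in a bag.
\end{enumerate}
\end{lem}

\begin{proof}
We recursively process connected sets $C$ with $|N(C)|\le b$, starting with $C=V(F)$. Let $Z$ consist of the vertices of $C$ with a neighbour outside $C$, or of any one vertex if $C=V(F)$. Then $|Z|\le b\Delta$. Take a rooted tree-decomposition $(B_x)_{x\in T}$ of $F[C]$ of width at most $w$. For each vertex of $Z$ choose a node whose bag contains it, and let $M$ be the closure of these nodes under lowest common ancestors. Then $|M|\le2|Z|$, so the new region $R=\bigcup_{x\in M}B_x$ has at most $m$ vertices.

For $x\in M$ let $x^+$ be its nearest proper ancestor in $M$, or $x$ itself if there is none. As $M$ is closed, the neighbours of any component of $T-M$ lie in some $\{x,x^+\}$. A vertex of $R$ that occurs in a bag of this component therefore lies in $B_x\cup B_{x^+}$. It follows that the sets $B_x\cup B_{x^+}$, on the tree with edges $xx^+$, form a tree-decomposition of $F[R]$.

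The graph $F[C\setminus R]$ has at most $m\Delta$ components. For each component $C'$ we have $N(C')\subseteq R$, because $Z\subseteq R$. All bags meeting $C'$ lie in one component of $T-M$, so $N(C')$ lies in some $B_x\cup B_{x^+}$. Processing $C'$ produces a child $R'$ of $R$ with $A(R')=N(C')$.
\end{proof}

The next lemma will embed one region. The principle that many cliques suffice to embed a sparse graph is the theme of~\cite{DS}. For bounded treewidth it has a very short proof.

\begin{lem}\label{lem:ratio}
Let $\lambda>0$, and let $\cK$ be a down-closed family of subsets of a non-empty set $W$ with at least $\lambda^b|W|^{2b}/(2b)!$ members of size $2b$. Then there is a non-empty down-closed $\cK'\subseteq\cK$ in which every member of size less than $b$ has at least $\lambda|W|/(2b)$ extensions by one element.
\end{lem}

\begin{proof}
Let $f_h$ be the number of $h$-sets in $\cK$. Since $b!f_b\le|W|^b$, there is $h$ with $b<h\le2b$ and $h!f_h\ge\lambda|W|\,(h-1)!f_{h-1}$. Thus $f_h\ge\lambda|W|f_{h-1}/(2b)$. As long as some $(h-1)$-set lies in a positive number of the remaining $h$-sets that is less than $\lambda|W|/(2b)$, delete those $h$-sets. Fewer than $f_h$ sets are deleted. Let $\cK'$ be the down-closure of the rest.
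\end{proof}

We also need a counting version of the argument of Erd\H os and Szekeres~\cite{ES}.

\begin{lem}\label{lem:ES}
Let $K\ge1$, $\gamma=(4q)^{-qK}$ and $C\subseteq[q]$, and let the pairs of a set $X$ with $|X|\ge2/\gamma$ be $q$-coloured. Then one of the following holds.
\begin{enumerate}[label=\rm(\alph*)]
\item For some $c\in C$, a set $Y\subseteq X$ with $|Y|\ge\gamma|X|$ contains at least $|Y|^2/(2q)$ ordered pairs of colour $c$.
\item For some $c\notin C$, the set $X$ contains at least $(\gamma|X|)^K$ ordered $c$-cliques of size $K$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that (a) fails, and put $y=\gamma|X|\ge2$. In any $Y\subseteq X$ with $|Y|\ge y$, the most frequent colour has at least $|Y|^2/(2q)$ ordered pairs, and so lies outside $C$. Let $(a_c)_{c\notin C}$ be non-negative integers with sum $a$. We show by induction on $a$ that if $|Y|\ge(4q)^ay$, then for some $c\notin C$ the set $Y$ contains at least $y^{a_c}$ ordered $c$-cliques of size $a_c$. Taking all $a_c=K$ then gives (b).

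The statement is trivial if some $a_c=0$. Otherwise let $c$ be the most frequent colour in $Y$. At least $|Y|/(4q)\ge y$ elements have at least $|Y|/(4q)$ $c$-neighbours in $Y$. Apply the induction hypothesis to each of these neighbourhoods, with $a_c$ lowered by one. If some application returns a colour other than $c$, we are done. If not, we obtain $y\cdot y^{a_c-1}$ ordered $c$-cliques.
\end{proof}

Our expander is described by the following lemma. The second half of its proof is the extension argument of Friedman and Pippenger~\cite{FP}.

\begin{lem}\label{lem:game}
For all $D\ge5$ and $n\ge1$ there are a set $V$ of size $160D^4n$ and involutions $\sigma_1,\dots,\sigma_D$ of $V$ for which the following game can be played for $2n$ rounds. Initially one arbitrary vertex is marked. In each round an adversary names a vertex $v$ not named before, and we must mark $D-4$ previously unmarked vertices of the form $\sigma_i(v)$.
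\end{lem}

\begin{proof}
Let $N=80D^4n$ and $M=2nD$. Let the $\sigma_i$ be independent random perfect matchings between two classes of size $N$, and write $\Gamma(X)=\bigcup_i\sigma_i(X)$. Let $X$ be a set of $x\le2M=N/(20D^3)$ vertices in one class, and reveal their $Dx$ partners one at a time. Each repeats an earlier one with conditional probability at most $2Dx/N$. So $|\Gamma(X)|<(D-3)x$ has probability at most $\binom{Dx}{3x}(2Dx/N)^{3x}\le(2D^2x/N)^{3x}$. The sum over all $X$ is at most $2\sum_{x=1}^{2M}(8eD^6x^2/N^2)^x<1$. Hence we may assume that $|\Gamma(X)|\ge(D-3)|X|$ for all $X\subseteq V$ with $|X|\le2M$.

We mark vertices one at a time. Let $Z$ be the marked set, so that $|Z|\le M$ throughout, and let $a(v)$ be the number of vertices marked so far in response to $v$. The function
\[
\Phi(X)=|\Gamma(X)\setminus Z|-\sum_{x\in X}\big(D-4-a(x)\big)
\]
is submodular, and $\Phi(X)\ge|X|-|Z|$ for $|X|\le2M$. We maintain $\Phi(X)\ge0$ for all such $X$, which holds at the start. Call $X$ \emph{tight} if $|X|\le2M$ and $\Phi(X)=0$. Tight sets have size at most $M$, so by submodularity a union of tight sets is tight.

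Suppose that $a(v)<D-4$, and let $X$ be the union of the tight sets avoiding $v$. Since $\Phi(X\cup\{v\})\ge0$, some $\sigma_i(v)$ lies outside $Z\cup\Gamma(X)$. Mark it in response to $v$. This does not decrease $\Phi$ on tight sets or on sets containing $v$, and it decreases $\Phi$ by at most one on other sets.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tw}]
We first treat connected $F$. Set
\begin{gather*}
\delta=\frac1{8q},\qquad K=32qb,\qquad\gamma=(4q)^{-qK},\qquad\alpha=\frac{(\gamma/2)^{32q}}{2b},\\
\rho_j=\alpha^{8^{q-j}}\quad(0\le j\le q),\qquad D=\lceil2m\Delta/\rho_0\rceil,\qquad t=D^{2q+1}.
\end{gather*}
Thus $\rho_j=\rho_{j+1}^8$, and for all $j$ we have
\begin{equation}\label{eq:small}
\rho_j\le\alpha\le\frac{2^{-K}\gamma}{32q^2}\qquad\text{and}\qquad\rho_0t\ge D^{2q}\ge2/\gamma.
\end{equation}
Take $V$ and $\sigma_1,\dots,\sigma_D$ from Lemma~\ref{lem:game}, and let $H$ be the graph on $V$ with edges $v\sigma_i(v)$. The host $G$ has vertex set $V\times[t]$. Distinct vertices $(v,z)$ and $(v',z')$ are adjacent if $v$ and $v'$ are at distance at most $2q$ in $H$. Then
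\begin{equation}\label{eq:edges}
e(G)\le|V|t^2D^{2q}=160D^{6q+6}n\le D^{10q}n.
\end{equation}
Fix a $q$-colouring of $E(G)$.

We parametrise balls by walks. Let $B_0=[t]$ and $B_{j+1}=[D]\times B_j$. For $v\in V$ define $\pi_v\colon B_j\to V(G)$ recursively, by $\pi_v(z)=(v,z)$ on $B_0$ and $\pi_v(i,x)=\pi_{\sigma_i(v)}(x)$ on $B_{j+1}$. For $j\le q$ the image of $B_j$ is a clique, so the colouring of $G$ pulls back to a colouring $\chi_v$ of the pairs of $B_j$. Pairs with equal images are given colour $1$. The \emph{slices} of a set $U\subseteq B_{j+1}$ are the sets $U^i=\{x\colon(i,x)\in U\}$. Note that $\chi_v$ on $\{i\}\times B_j$ is a copy of $\chi_{\sigma_i(v)}$ on $B_j$.

A set $W\subseteq B_j$ is a \emph{$c$-core at $v$} if $|W|\ge D^{2q}$ and, under $\chi_v$, it contains at least $(\gamma|W|)^K$ ordered $c$-cliques of size $K$.

\begin{defn}
Let $0\le j<q$, $c\in[q]$ and $\rho=\rho_{j+1}$. A \emph{$(j,c)$-system} is a family $(U_r)_{r\in V}$ of subsets of $B_{j+1}$, not all empty, with the following properties.
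\begin{enumerate}[label=(S\arabic*)]
\item Every subset of a slice $U_r^i$ of size at least $\rho_j|B_j|$ contains a $c$-core at $\sigma_i(r)$.
\item If $U_r\ne\varnothing$, then $|U_r|\ge\rho^3|B_{j+1}|$, and under $\chi_r$ every element of $U_r$ has at least $\delta|U_r|$ $c$-neighbours in $U_r$.
\item For all $u\in V$ and $x\in B_j$, the number of $i$ with $x\in U^i_{\sigma_i(u)}$ is either zero or at least $\rho^3D$. In the second case $x$ is \emph{active at $u$}.
\end{enumerate}
\end{defn}

\begin{claim}\label{cl:system}
There is a $(j,c)$-system for some $j$ and $c$.
\end{claim}

\begin{proof}
Call $v$ \emph{$j$-bad} if some subset of $B_j$ of size at least $\rho_j|B_j|$ contains cores at $v$ in at most $j$ colours. No vertex is $0$-bad, by~\eqref{eq:small} and Lemma~\ref{lem:ES} with $C=\varnothing$. Every vertex is $q$-bad. So there is $j<q$ such that at most $\rho_j|V|$ vertices are $j$-bad and, with $\rho=\rho_{j+1}$, more than $\rho|V|$ vertices are $(j+1)$-bad.

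The $\sigma_i$ are permutations. Hence at most $2\rho_j|V|/\rho\le\rho|V|/2$ vertices $r$ have $\sigma_i(r)$ $j$-bad for more than $\rho D/2$ indices $i$. Let $r$ be any other $(j+1)$-bad vertex. Take a set witnessing that $r$ is $(j+1)$-bad, and delete its slices for which $\sigma_i(r)$ is $j$-bad. What remains is a set $X\subseteq B_{j+1}$ with $|X|\ge\rho|B_{j+1}|/2$. Let $C$ be the set of colours of the cores at $r$ contained in $X$, so that $|C|\le j+1$. A subset of a slice of $X$ of size at least $\rho_j|B_j|$ contains cores in at least $j+1$ colours. It therefore contains a core in \emph{every} colour of $C$.

Apply Lemma~\ref{lem:ES} to $X$ and $C$. Outcome (b) would make $X$ a core in a colour outside $C$. So there are $c\in C$ and $X_r\subseteq X$ such that $|X_r|\ge\gamma\rho|B_{j+1}|/2$ and $X_r$ contains at least $|X_r|^2/(2q)$ ordered pairs of colour $c$. One colour $c$ arises in this way for at least $\rho|V|/(2q)$ vertices $r$. Put $X_r=\varnothing$ for all other $r$. The sets $X_r$ satisfy (S1), and
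\[
\Sigma:=\sum_r|X_r|\ge\frac{\gamma\rho^2}{4q}|V||B_{j+1}|.
\]

Start with $U_r=X_r$, and perform the following deletions for as long as possible.
\begin{itemize}
\item Delete from $U_r$ an element with fewer than $\delta|X_r|$ $c$-neighbours in $U_r$.
\item If $(u,x)$ violates (S3), delete $(i,x)$ from $U_{\sigma_i(u)}$ for every $i$.
\end{itemize}
Let $e_r$ count the ordered pairs of colour $c$ in $U_r$, and consider the sum of $e_r/|X_r|$ over the non-empty $X_r$. Initially it is at least $\Sigma/(2q)$. Deletions of the first kind lower it by at most $2\delta\Sigma=\Sigma/(4q)$ in total. The second kind occurs at most once for each $(u,x)$. These deletions lower the sum by less than $2\rho^3D|V||B_j|$, which is at most $\Sigma/(4q)$ by~\eqref{eq:small}. So some $U_r$ is non-empty at the end. Every non-empty $U_r$ then has size at least $\delta|X_r|\ge\rho^3|B_{j+1}|$, and (S1)--(S3) hold.
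\end{proof}

\begin{claim}\label{cl:embed}
If there is a $(j,c)$-system, then $G$ contains a copy of $F$ in colour $c$.
\end{claim}

\begin{proof}
Let $\rho=\rho_{j+1}$. We embed the regions from Lemma~\ref{lem:regions}, parents before children, while playing the game of Lemma~\ref{lem:game}. Each region uses two rounds. An index $i$ is \emph{fresh} in the round for $v$ if $\sigma_i(v)$ is marked in that round; we keep one such index for each newly marked vertex.

Before its turn, a region $R$ is given a marked vertex $u_R$ that has not been named, with different regions receiving different vertices. It is also given a set $S_R\subseteq B_j$ of at least $\rho^4|B_j|$ elements active at $u_R$. Every vertex of $\pi_{u_R}(S_R)$ will be equal to, or joined in colour $c$ to, the image of each vertex of $A(R)$. So it suffices to embed $F[R]$ in colour $c$ into unused vertices of $\pi_{u_R}(S_R)$. For the root region we take a slice $U_r^i$ with at least $\rho^3|B_j|$ elements, which exists by (S2), and we let $\sigma_i(r)$ be the initially marked vertex.

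Now let $R$ be the current region, and write $u=u_R$ and $S=S_R$. Name $u$. By (S3) we have $\sum_i|S\cap U^i_{\sigma_i(u)}|\ge\rho^3D|S|$. Only four indices are not fresh, and $\rho^3D\ge8$. So for some fresh $i$ and $r=\sigma_i(u)$ we have
\[
|S\cap U_r^i|\ge\rho^3|S|/2\ge\rho_j|B_j|.
\]
By (S1), $S\cap U_r^i$ contains a $c$-core $W$ at $u$. We identify $W$ with $\{i\}\times W\subseteq U_r$.

Let $\cK$ be the down-closed family of $c$-cliques in $W$ that have at least $2\rho^4|B_{j+1}|$ common $c$-neighbours in $U_r$. Let $Q\subseteq W$ be a $c$-clique of size $K$. By (S2), at least $\delta|U_r|/2$ elements of $U_r$ have at least $\delta K/2=2b$ $c$-neighbours in $Q$. So some $2b$-subset of $Q$ has at least $2^{-K}\delta|U_r|/2$ common $c$-neighbours, and by~\eqref{eq:small} this subset belongs to $\cK$. The number of $2b$-sets in $\cK$ is therefore at least
\[
\frac{(\gamma|W|)^K}{K!}\cdot\frac{(K-2b)!}{|W|^{K-2b}}\ge\frac{(\gamma/2)^K|W|^{2b}}{(2b)!}.
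\]
Lemma~\ref{lem:ratio} gives a family $\cK'\subseteq\cK$ whose members of size less than $b$ have at least $\alpha|W|\ge\alpha D^{2q}$ extensions each.

Go through the tree-decomposition of $F[R]$ from its root. Map the vertices into $W$ one at a time, keeping the image of the current bag in $\cK'$. We must avoid the elements $x$ for which $\pi_u(x)$ is already used. A set $\{v\}\times[t]$ receives vertices only from regions $R'$ for which $H$ has a walk of length $j$ from $u_{R'}$ to $v$. Hence it contains at most $D^jm$ used vertices. Summing over the $D^j$ index sequences, at most $D^{2j}m<\alpha D^{2q}$ elements of $B_j$ must be avoided. So $R$ can be embedded.

For each child $R'$ of $R$, the image of $A(R')$ lies in $\cK$. Its common $c$-neighbourhood $Y\subseteq U_r$ thus has at least $\rho^4D\ge m\Delta+4$ slices of size at least $\rho^4|B_j|$. Name $r$. As $R$ has at most $m\Delta$ children, we can give them distinct fresh indices $i'$, each indexing such a slice for its child. Put $u_{R'}=\sigma_{i'}(r)$ and $S_{R'}=Y^{i'}$. These have the required properties.
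\end{proof}

The two claims show that $G\to(F)_q$. If $F$ is disconnected, we first join its components in a path-like fashion. This keeps the treewidth at most $w$ and replaces $\Delta$ by $\Delta+2$. In either case $D=O(w^2\Delta^2/\rho_0)$ and $\log(1/\rho_0)=O(8^qwq^3\log q)$, so~\eqref{eq:edges} gives the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:paths}]
The graph $P_n^k$ has treewidth at most $k$ and maximum degree at most $2k\le2^k$. So the upper bound follows from Theorem~\ref{thm:tw}.

For the lower bound we use an observation of Burr, Erd\H os and Lov\'asz~\cite{BEL}. Let $G\to(P_n^k)_q$ and $R=r_q(K_{k+1})$. The vertices of degree less than $R-1$ induce a graph with a homomorphism to $K_{R-1}$. Pull back a colouring of $K_{R-1}$ with no monochromatic $K_{k+1}$, and colour the other edges of $G$ arbitrarily. Every monochromatic $K_{k+1}$ now contains a vertex of degree at least $R-1$. Since $P_n^k$ contains $\lfloor n/(k+1)\rfloor$ disjoint copies of $K_{k+1}$, we get
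\begin{equation}\label{eq:lower}
\sr_q(P_n^k)\ge\frac{r_q(K_{k+1})-1}{2}\left\lfloor\frac n{k+1}\right\rfloor.
\end{equation}
As $r_q(K_{k+1})\ge2^{(k+1)/2}$ by~\cite{Er}, this suffices for large $k$. For bounded $k$, splitting the edges of $G$ evenly between two colours shows that $e(G)\ge2e(P_n^k)-1\ge3n/2$.
\end{proof}

\section{Proof of Theorem~\ref{thm:dim}}\label{sec:dim}

Let the graphs in $\cC$ have maximum degree at most $\Delta$, and let $\cC$ have asymptotic dimension less than $s$. Call an ordered pair $(\tau,\tau')$ of elements of $[T]^r$ \emph{admissible} if $\tau_i\le\tau_i'$ for all $i$, and the inequality is strict for $i=r$ and for at most $s$ other indices.

The first lemma replaces the shifted tilings from Section~\ref{sec:outline}.

\begin{lem}\label{lem:cells}
For every $r\ge2$ there are $L$ and $T$ such that each $F\in\cC$ has vertex partitions $\cP_1,\dots,\cP_r$ into \emph{cells} of size at most $L$, where $\cP_r$ consists of singletons, and a labelling of the cells by elements of $[T]$, with the following properties. Let $\tau(v)\in[T]^r$ list the labels of the cells containing $v$.
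\begin{enumerate}[label=\rm(\roman*)]
\item Every edge can be written as $uv$ with $(\tau(u),\tau(v))$ admissible.
\item For every cell $X$ and every $i$, the cells of $\cP_i$ that meet $X\cup N(X)$ have distinct labels.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\kappa=\Delta+1$, and let $\psi\colon V(F)\to[\kappa]$ be a proper colouring. Take $U_1,\dots,U_s$ from the definition of asymptotic dimension, with $\ell=2\kappa r$. Put $h_c(v)=\operatorname{dist}(v,U_c)+\psi(v)$, which may be infinite. For $i<r$, let $c_i(v)$ be the least $c$ with $h_c(v)\le\kappa i$. It exists because $v$ lies in some $U_c$. For this $c$, choose a vertex of $U_c$ within distance $\kappa i$ of $v$. The cell of $v$ in $\cP_i$ is specified by $c$ and by the component of $F^\ell[U_c]$ containing the chosen vertex. Cells have bounded diameter in $F$, and hence bounded size.

Let $uv$ be an edge with $\psi(u)<\psi(v)$. Then $h_c(u)\le h_c(v)\le h_c(u)+\kappa$ for all $c$, so $c_i(u)\le c_i(v)$. If equality holds, then $u$ and $v$ lie in the same cell of $\cP_i$, by the choice of $\ell$. If not, then $h_c(u)\le\kappa i<h_c(v)$ for $c=c_i(u)$. For each $c$ this happens for at most one $i$. So at most $s$ of the partitions $\cP_1,\dots,\cP_{r-1}$ separate $u$ from $v$.

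Put $c_r=\psi$. Each cell of $\cP_i$ is required by (ii) to differ from a bounded number of other cells. So a greedy colouring with a bounded number of colours meets these requirements. Label each cell by the pair consisting of its value of $c_i$ and its greedy colour, and order the labels lexicographically.
\end{proof}

Let $W$ be given by Theorem~\ref{thm:classical}(i) for $q$ and $s$. It is essential that $W$ does not depend on $r$. Call an ordered pair $(x,x')$ of distinct elements of $[M]^m$ \emph{short} if $x\le x'$ coordinatewise and they differ in at most $W$ coordinates.

\begin{lem}\label{lem:template}
For all $r$ and $T$ there are $m\ge rW$ and $M$ such that the following holds. For every $q$-colouring of the short pairs in $[M]^m$ there are disjoint non-empty sets $I_1,\dots,I_r\subseteq[m]$ and a map $\varphi\colon[T]^r\to[M]^m$ such that
\begin{enumerate}[label=\rm(\roman*)]
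\item for $j\in I_i$, the coordinate $\varphi(\tau)_j$ is a strictly increasing function of $\tau_i$ alone, and all other coordinates are constant;
\item the images of the admissible pairs are short and all have the same colour.
\end{enumerate}
\end{lem}

\begin{proof}
Take $m$ from Theorem~\ref{thm:classical}(ii) with $m'=rW$, and let $M$ be large. The short pairs that differ precisely on $J\subseteq[m]$ correspond to the elements of $\prod_{j\in J}\binom{[M]}2\times\prod_{j\notin J}\binom{[M]}1$. Apply Theorem~\ref{thm:classical}(iii) once for each $J$. This gives $T$-sets $A_j\subseteq[M]$ such that the colour of a short pair in $\prod_jA_j$ depends only on $J$. Next pass to a set of $rW$ coordinates inside which it depends only on $|J|$. By the choice of $W$, there are $a,e\ge1$ such that the sizes $a,a+e,\dots,a+se\le W$ all give the same colour.

Among these $rW$ coordinates choose disjoint sets with $|I_r|=a$ and $|I_i|=e$ for $i<r$. For $j\in I_i$ let $\varphi(\tau)_j$ be the $\tau_i$th smallest element of $A_j$. For all other $j$ let it be $\min A_j$.
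\end{proof}

The last ingredient is a form of dependent random choice for hypergraphs; compare Conlon, Fox and Sudakov~\cite{CFS}. Guiding an embedding by one fixed tuple, as we do here, is also the method of~\cite{DS}. We need many options at each step.

\begin{lem}\label{lem:drc}
For all $h$ and $\delta>0$ there is $\beta>0$ such that the following holds. Let $Y$ be a finite set, and let $\cH\subseteq Y^h$ satisfy $|\cH|\ge\delta|Y|^h$. Consider a hypergraph whose vertices have \emph{types} in $[h]$. Suppose that, for every vertex $x$, the vertices in the union of the edges containing $x$ have distinct types.

Then the vertices can be given values in $Y$, one at a time in non-decreasing order of type, so that at each step at least $\beta|Y|$ values are permitted. Whichever permitted values are chosen, the values on each edge, placed in the coordinates given by their types, extend to an element of $\cH$.
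\end{lem}

\begin{proof}
Let $\kappa=2h2^{2^h}/\delta$. Choose $\beta_1,\dots,\beta_h\in(0,1)$ in turn so that $\kappa\beta_i\prod_{j<i}(2h/\beta_j)<1$.

Let $i\in[h]$, let $\cS$ be a family of subsets of $[i-1]$, and let $y\in Y^{i-1}$ and $z\in Y^h$. Define $O$ to be the set of $a\in Y$ such that, for every $S\in\cS$, the vector that equals $y$ on $S$, equals $a$ at $i$, and equals $z$ elsewhere lies in $\cH$. Call $y$ \emph{$(i,\cS)$-dangerous} if $z_i\in O$ and $|O|<\beta_i|Y|$. The set $O$ does not depend on $z_i$. So for uniformly random $y$ and $z$, this event has probability at most $\beta_i$. By Markov's inequality and a union bound, we can fix $z\in\cH$ such that, for all $(i,\cS)$, the proportion of dangerous $y$ is at most $\kappa\beta_i$.

Call two vertices \emph{neighbours} if they share an edge. For a vertex $x$ of type $i$, let $\cS_x$ contain, for each edge through $x$, the set of types less than $i$ in that edge. Let $y_x\in Y^{i-1}$ list the values of the neighbours of $x$ of smaller type; coordinates that belong to no neighbour are irrelevant. The \emph{risk} of $x$ is the probability that $y_x$ is $(i,\cS_x)$-dangerous when the values not yet assigned are chosen uniformly and independently. Initially it is at most $\kappa\beta_i$.

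We maintain two properties. First, the values assigned so far on any edge, completed by $z$, form an element of $\cH$. Second, assigning a vertex of type $j$ multiplies any risk by at most $2h/\beta_j$.

When $x$ is reached, its risk is less than $1$ by the choice of $\beta_i$, so $y_x$ is not dangerous. The first property says that $z_i$ lies in the set $O$ defined by $\cS_x$ and $y_x$. Hence $|O|\ge\beta_i|Y|$, and every value in $O$ preserves the first property. By Markov's inequality, each of the fewer than $h$ neighbours of $x$ excludes at most $\beta_i|Y|/(2h)$ values on account of the second property. So we may take $\beta=\min_i\beta_i/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
Fix $r\ge\max\{2,W/\eps\}$. Take $L$ and $T$ from Lemma~\ref{lem:cells}, and then $m$ and $M$ from Lemma~\ref{lem:template}. Let $1/\delta$ be an upper bound on the number of possible outcomes of Lemma~\ref{lem:template}, where an outcome consists of the sets $I_i$, the map $\varphi$ and the colour. Take $\beta$ from Lemma~\ref{lem:drc} with $h=rT$. None of these constants depends on $n$. By Bertrand's postulate there is a prime $p>m$ with $p=O(n^{1/r})$ and
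\[
Q:=\frac{\beta p}{4L}\ge\max\{2L,n^{1/r}\}.
\]
For $j\in[m]$ let $v_j=(1,j,\dots,j^{r-1})\in\FF_p^r$. Any $r$ of these vectors form a basis. The host $G$ has vertex set $\FF_p^r$, and two distinct vertices are adjacent if their difference is a linear combination of at most $W$ of the $v_j$. Then
\[
e(G)\le p^r(mp)^W=O(n^{1+W/r})=O(n^{1+\eps}).
\]
Fix a $q$-colouring of $E(G)$.

Each array $y\in\FF_p^{[m]\times[M]}$ defines a map $\pi_y\colon[M]^m\to\FF_p^r$ by $\pi_y(x)=\sum_jy_{j,x_j}v_j$. It sends each short pair to an edge or to a single vertex. Pull back the colouring, using colour $1$ in the second case, and apply Lemma~\ref{lem:template}. One outcome $(I_1,\dots,I_r,\varphi,c)$ occurs for a proportion at least $\delta$ of the arrays.

Choose $j_i\in I_i$ and put $e_i=v_{j_i}$, so that $e_1,\dots,e_r$ is a basis. As $\tau_i$ runs through $[T]$, the coordinate $\varphi(\tau)_{j_i}$ selects $T$ distinct entries in row $j_i$ of the array. Rename them $y_{i,1},\dots,y_{i,T}$. By averaging, we can fix all the other entries so that our outcome occurs for a set $\cH\subseteq\FF_p^{[r]\times[T]}$ of density at least $\delta$. Now
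\begin{equation}\label{eq:point}
\pi_y(\varphi(\tau))=g(\tau)+\sum_{i=1}^ry_{i,\tau_i}e_i,
\end{equation}
where the vector $g(\tau)$ depends only on $\tau$ and the fixed entries. If $y\in\cH$ and $(\tau,\tau')$ is admissible, then the two corresponding points~\eqref{eq:point} are equal or joined in colour $c$.

Take the partitions of $F$ from Lemma~\ref{lem:cells}, regarding cells of different partitions as different objects. Give a cell of $\cP_i$ with label $a$ the type $(i,a)$, and order the types lexicographically. For each edge $uv$ of $F$, form the hyperedge consisting of all cells that contain $u$ or $v$. By Lemma~\ref{lem:cells}(ii), Lemma~\ref{lem:drc} applies with $Y=\FF_p$. Let $y(X)$ be the value given to the cell $X$, let $X_i(v)$ be the cell of $\cP_i$ containing $v$, and put
\[
f(v)=g(\tau(v))+\sum_{i=1}^ry(X_i(v))\,e_i.
\]
For each edge $uv$, the values on its hyperedge extend to an element of $\cH$. By~\eqref{eq:point} and Lemma~\ref{lem:cells}(i), the points $f(u)$ and $f(v)$ are equal or joined in colour $c$. It remains to choose the permitted values so that $f$ is injective.

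The \emph{$i$-prefix} of $v$ is the list of the first $i$ coordinates of $f(v)$ in the basis $e_1,\dots,e_r$. It is determined once $X_1(v),\dots,X_i(v)$ have values. We ensure that no $i$-prefix belongs to more than $Q^{r-i}$ vertices. This is true for $i=0$, since $n\le Q^r$.

Suppose that we are assigning $X\in\cP_i$, so that all cells of $\cP_1,\dots,\cP_{i-1}$ have values. Call a value \emph{blocked} if it would give some $v\in X$ an $i$-prefix that already belongs to at least $Q^{r-i}/2$ vertices. For a fixed $v$, different values give different extensions of the $(i-1)$-prefix of $v$, which belongs to at most $Q^{r-i+1}$ vertices. So $v$ blocks at most $2Q$ values. In total at most $2LQ<\beta p$ values are blocked, and we choose a permitted value that is not.

If $i<r$, each $i$-prefix then belongs to at most $Q^{r-i}/2+L\le Q^{r-i}$ vertices. If $i=r$, then $X$ is a single vertex, and it receives a point that has not been used. Hence $f$ is injective, and it embeds $F$ in colour $c$.
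\end{proof}

\section{Open questions}\label{sec:open}

We have not determined the base of the exponential in Theorem~\ref{thm:paths}. By~\eqref{eq:lower}, any upper bound on it is also an upper bound for diagonal Ramsey numbers, so it is natural to compare the two directly. For fixed $q$, Theorem~\ref{thm:paths} shows that $\sr_q(P_n^k)/n$ is polynomial in $r_q(K_{k+1})$. The degree of the polynomial that we obtain is exponential in $q$.

\begin{ques}
Is there an absolute constant $C$ such that $\sr_q(P_n^k)\le r_q(K_{k+1})^Cn$ for all $q,k\ge2$?
\end{ques}

Some polynomial dependence on $\Delta$ is needed in Theorem~\ref{thm:tw}, as double stars show, but we do not know the right power.

\begin{ques}
Can $\Delta^{20q}$ in Theorem~\ref{thm:tw} be replaced by a power of $\Delta$ that does not depend on $q$?
\end{ques}

The constants in Section~\ref{sec:dim} grow very quickly with $r$, so the $o(1)$ in Corollary~\ref{cor} tends to zero very slowly. The question of~\cite{CJ} remains open for every $d\ge2$, and it can be asked in greater generality.

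\begin{ques}
Is $\sr_q(F)=O(|V(F)|)$ for all $F$ in a class of bounded degree and finite asymptotic dimension?
\end{ques}

\end{document}
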